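\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bx}{\mathbf x}
\newcommand{\bt}{\mathbf t}
\newcommand{\one}{\mathbf 1}
\newcommand{\Mbar}{\overline M}
\newcommand{\eps}{\varepsilon}
\newcommand{\iu}{\mathtt i}
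\newcommand{\tw}{{\rm tw}}
\newcommand{\CR}{{\rm CR}}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Mir}{Mir}

\title{A global wave function for toric complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Coates and Iritani proved that the Gromov--Witten potentials of the weak Fano toric orbifolds with a given fan polytope are expansions of one global section of a Fock sheaf. They conjectured the same for Calabi--Yau hypersurfaces, whose quantum cohomology is not semisimple. We construct a global wave function for nef complete intersections in projective toric orbifolds, in every dimension and on the whole cohomology. It is single-valued, it is regular away from the discriminant, and it restricts to the Gromov--Witten theory of each crepant model. We deduce the Coates--Iritani conjecture whenever the non-ambient cohomology lies in the middle degree. For threefolds we show that the conjecture holds if and only if every divisor class is ambient. In particular it is false in general.
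\end{abstract}

\maketitle

\section{Introduction}

Gromov--Witten potentials are defined as power series at a large radius limit point. Mirror symmetry predicts that they are expansions of a single object on the moduli space of the mirror. This object should be singular only where the mirror degenerates, and its expansions at the other large radius limit points should be the potentials of the other crepant models.

Coates and Iritani \cite{CI} made this precise by means of their Fock sheaf. Their main application \cite[Theorem 1.4]{CI} is a global section of the B-model Fock sheaf which restricts to the potential of every compact weak Fano toric orbifold with a given fan polytope. The section is defined by Givental's formula and identified using Teleman's theorem \cite{Tel}, so the argument depends on semisimplicity. For Calabi--Yau hypersurfaces the existence of a global section is left as a conjecture \cite[\S8.2]{CI}. In this paper we remove semisimplicity and determine what happens to the conjecture.

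\medskip\noindent
{\bf Toric Complete Intersections.}
Let $Y$ be a general complete intersection of $c\ge0$ base point free divisors in a projective toric orbifold, and suppose that $-K_Y$ is nef in the sense of Assumption \ref{ass}. Variation of GIT gives crepant models $Y_C$ of $Y$, indexed by chambers $C$. Each has a large radius limit point $o_C$ at the boundary of a torus $\cM$. Let $\cM^\circ\subset\cM$ be the complement of the discriminant, and let $f_C$ be the leading coefficient of the $I$-function of $Y_C$. A \emph{field theory} on a TP structure is a cohomological field theory (CohFT) for each polarization, these being related by Givental's Feynman rule. Precise definitions are in \S\ref{sec:notation}.

\begin{theorem}\label{thm:main}
There are an algebraic TP structure $\sF$ over $\cM^\circ$, an algebraic section $\zeta$ of $\sF$, and an algebraic field theory $\Omega$ on $\sF$ with the following properties for every crepant model $Y_C$.
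\begin{enumerate}
\item The Gromov--Witten classes $\Omega^{Y_C}_{g,n}$, taken along the mirror map, converge on a neighbourhood $U_C$ of $o_C$ which is independent of $g$ and $n$.
\item Over the universal cover of $U_C$ there is an isomorphism $\Psi_C$ from $\sF$ to the A-model TP structure on the whole of $H^*_\CR(Y_C)$. For some constant $\gamma_C\ne0$ it takes
\[
\zeta\ \text{ to }\ \gamma_Cf_C\one,\qquad\qquad
\Omega_{g,n}\ \text{ to }\ (\gamma_Cf_C)^{2-2g-n}\,\Omega^{Y_C}_{g,n}.
\]
\end{enumerate}
In the Calabi--Yau case $\sF$ is graded and $\Psi_C$ preserves the grading.
\end{theorem}

Thus, in an algebraic polarization over an open subset of $\cM^\circ$, all Gromov--Witten classes are regular functions, and the same functions serve for every crepant model. For $c=0$ we obtain the Taylor expansion of the Coates--Iritani section along their whole B-model moduli space, including the points which are not semisimple (Remark \ref{rem:toric}).

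\medskip\noindent
{\bf The Conjecture of Coates and Iritani.}
Let $\Delta$ be a reflexive polytope. The conjecture concerns the anticanonical hypersurfaces in the weak Fano toric orbifolds with fan polytope $\Delta$. It is formulated under two hypotheses, recalled in \S\ref{sec:CY}; one of them is that some such hypersurface $Y$ is a manifold. It uses the Fock sheaf of the \emph{ambient} cohomology, that is, of the classes restricted from the toric orbifold. This turns out to matter.

\begin{theorem}\label{thm:CY}
Let $\Delta$ and the manifold $Y$ be as above.
\begin{enumerate}
\item If all cohomology of $Y$ outside the middle degree is ambient, then the conjecture holds for $\Delta$. This applies if $\dim Y\le2$, and in any dimension if $Y$ lies in a toric Fano manifold.
\item If $\dim Y=3$, then the conjecture holds for $\Delta$ if and only if $H^2(Y)$ is ambient.
\end{enumerate}
\end{theorem}

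For example, the conjecture fails for hypersurfaces of degree $9$ in $\PP(1,1,1,3,3)$. The reason is that non-ambient classes run through the loops of Feynman graphs even when all insertions are ambient. Theorem \ref{thm:main} keeps these classes, and may be read as the corrected conjecture.

We do not know whether the condition in (1) is necessary when $\dim Y\ge4$. Theorem \ref{thm:main} gives all derivatives of the potentials in the directions of big quantum cohomology, but we prove convergence in such directions only in the situation of Theorem \ref{thm:CY}.

\medskip\noindent
{\bf A Fano Orbifold Containing Every Model.}
We construct one Fano orbifold $W$ with a torus action such that every $Y_C$ occurs in the fixed locus. The Gromov--Witten classes of $W$ are polynomial in the Novikov variables. By localization, each $Y_C$ contributes a direct summand to them. These summands are branches of a single summand, which stays separated from the rest of the theory over all of $\cM^\circ$. A cyclic symmetry of $W$ gives it an algebraic filtration, and $(\sF,\Omega)$ comes from the associated graded object.

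\section*{Relation to Other Work}

The closest earlier work is that of Chang--Guo--Li \cite{CGL1,CGL2}, who proved polynomiality and the BCOV Feynman rule for the quintic using mixed spin $P$-fields. We take two ideas from them: to embed a Calabi--Yau theory in a polynomial one, and to use $N$th roots of unity as equivariant parameters. Guo--Janda--Ruan \cite{GJR} treat the quintic by logarithmic methods. Further results for one-parameter families and Fermat hypersurfaces are in \cite{Lei,CGYZ,LG1,LG2}.

Fan--Lee \cite{FL} study a hypersurface as a fixed component of a master space, and Gu\'er\'e \cite{Gue} localizes on families over affine space. The equations of $W$ are a form of the Cayley trick, used in \cite{KKLL} to construct Fano hosts. Proposition \ref{prop:loc} is Givental's localization argument \cite{Giv}, carried out for toric bundles in \cite{CGT}.

The genus-zero Crepant Transformation Conjecture for toric complete intersections is proved in \cite{CIJ}. Higher-genus results for toric targets which go beyond \cite{CI} are in \cite{Ir3,TR}. Extension across the non-semisimple locus was proved in singularity theory by Milanov \cite{Mil}.

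\section*{Plan of the Paper}

We fix notation in \S\ref{sec:notation} and prove the localization formula in \S\ref{sec:loc}. We construct $W$ in \S\ref{sec:W} and expand its theory at a fixed component in \S\ref{sec:exp}. Theorem \ref{thm:main} is proved in \S\ref{sec:global}, and Theorem \ref{thm:CY} in \S\ref{sec:CY}.

\section{Notation and Conventions}\label{sec:notation}

The degree of a cohomology class means half of its real, age-shifted degree. Odd classes are allowed, and Koszul signs are suppressed.

\subsection{Field Theories}
A CohFT on a space $V$ with pairing $\eta$ is a symmetric system of maps $\Omega_{g,n}\colon V^{\otimes n}\to H^*(\Mbar_{g,n})$ satisfying the gluing axioms. We do not require a unit. We allow arguments in $V[\![z]\!]$, with $z$ acting as the $\psi$-class of the marked point, and we pair two such series by $\eta(f(-z),g(z))$.

Let $A\colon V'[\![z]\!]\to V[\![z]\!]$ be a $z$-linear isometric isomorphism. We write $A^*\Omega$ for the usual sum over stable graphs, with $\Omega$ at the vertices, $A(\psi)$ on the legs, and
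\begin{equation}\label{eq:edge}
\frac{\eta^{-1}-\big(A(\psi')\otimes A(\psi'')\big)\eta'^{-1}}{\psi'+\psi''}
\end{equation}
on the edges. It is a CohFT on $V'$, and $(AB)^*=B^*A^*$ \cite[\S2]{PPZ}. No translation is included in $A^*$. If $T\in zV[\![z]\!]$ has topologically nilpotent coefficients, the translate $T\cdot\Omega$ is the CohFT $\sum_m\frac1{m!}p_{*}\Omega_{g,n+m}(\,\cdot\,,T,\dots,T)$, where $p$ forgets the last $m$ points.

\begin{definition}
A \emph{TP structure} is a locally free $\cO[z]$-module $\sF$ with a flat connection $\nabla\colon\sF\to z^{-1}\sF\otimes\Omega^1$ and a flat non-degenerate pairing which is symmetric and sesquilinear for $z\mapsto-z$. A \emph{frame} is an $\cO$-submodule $V$ of the $z$-adic completion of $\sF$ such that $V[\![z]\!]$ is the whole completion and the pairing on $V$ is independent of $z$.

A \emph{field theory} on $\sF$ assigns a CohFT $\Omega^V$ to each local frame, so that $\Omega^{V'}=A^*\Omega^V$ for the identification $A\colon V'[\![z]\!]=V[\![z]\!]$. It is \emph{algebraic} if its coefficients in algebraic frames are regular functions.
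\end{definition}

Frames exist Zariski locally. If a basis has Gram matrix $g(z)$, multiplying it by $(g(0)^{-1}g(z))^{-1/2}$ gives a frame. We call this \emph{straightening} the basis.

\subsection{Gromov--Witten Theory}
For an orbifold $Z$, let $\Omega^Z_\tau$ be its Gromov--Witten CohFT shifted by $\tau$, with Novikov variables $q^\beta$ and quantum product $\star$. As in \cite{CI} we put
\[
M^Z(\tau)v=v+\sum_{\beta,m,\alpha}\frac{q^\beta}{m!}\Big\langle\frac{\phi^\alpha}{-z-\psi},\tau,\dots,\tau,v\Big\rangle_{0,m+2,\beta}\phi_\alpha .
\]
The $J$-function is $J=-zM^Z\one=-z+\tau+O(z^{-1})$, and $\partial_vJ=M^Zv$. The operator $M^Z$ takes the connection $\nabla=d-z^{-1}d\tau\star$ to the trivial one. For a divisor class $\chi$ let $\partial_\chi q^\beta=(\chi\cdot\beta)q^\beta$. Then $M^Z$ also takes $\partial_\chi-z^{-1}\chi\star$ to $\partial_\chi-z^{-1}\chi$.

\subsection{Toric Complete Intersections}
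Let $T$ be a torus with cocharacter lattice $\LL$. Let it act on $\C^n$ with characters $D_1,\dots,D_n$ which generate $\LL^\vee$ and lie in an open half-space. A point $x$ is \emph{$\theta$-semistable} if $\theta\in\cone(D_i:x_i\neq0)$. Each chamber $C$ of the secondary fan gives a projective toric orbifold $X_C$. Choose characters $L_1,\dots,L_c$ and put
\[
L_0=D_1+\dots+D_n-L_1-\dots-L_c .
\]

\begin{assumption}\label{ass}
The characters $L_0,\dots,L_c$ lie in the closure of one chamber. For $1\le a\le c$, the monomials of weight $L_a$ have no common zero on the $L_a$-semistable locus.
\end{assumption}

The second condition says that the polytope of monomials of weight $L_a$ has integral vertices. Call a chamber \emph{nef} if its closure contains $\sum D_i=\sum_{a\ge0}L_a$. Since the chambers form a fan, the closure of a nef chamber contains every $L_a$. Let $s_a$ be a general polynomial of weight $L_a$, for $1\le a\le c$. The \emph{crepant models} are the orbifolds $Y_C=\{s_1=\dots=s_c=0\}\subset X_C$ with $C$ nef. We assume that they are non-empty, and write $\delta$ for their dimension. The \emph{Calabi--Yau case} is $L_0=0$.

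For a class $\chi$ and $m\in\Q$ put
\[
\langle\chi;m\rangle=\frac{\prod_{b\le0}(\chi-bz)}{\prod_{b\le m}(\chi-bz)}\qquad(b\in m+\Z).
\]
Let $\cM=\Spec\C[\LL]$, with monomials $y^d$. The $I$-function of $Y_C$ is
\begin{equation}\label{eq:I}
I_C=\sum_dy^dI_d,\qquad I_d=\prod_i\langle D_i;D_i\cdot d\rangle\prod_{a\ge1}\prod_{b=1}^{L_a\cdot d}(L_a-bz)\,\one_d .
\end{equation}
Here $d\in\LL_\Q$ runs over the elements with $C\subset\cone(D_i:D_i\cdot d\in\Z_{\ge0})$, and $\one_d$ is the unit of the sector determined by $d$ modulo $\LL$, as in \cite{CCIT}. The series has degree zero if $\deg z=1$ and $\deg y^d=L_0\cdot d\ge0$. Hence
\[
I_C=f_C(y)\big(\one-\tau'_C(y)/z+O(z^{-2})\big).
\]
The mirror map is $\tau_C=\log y+\tau'_C$. We write $\Omega^{Y_C}$ for the CohFT with Novikov variables $y^d$ and shift $\tau'_C$. The \emph{A-model TP structure} is $H^*_\CR(Y_C)\otimes\cO[z]$ with the connection $d-z^{-1}d\tau_C\star$. A \emph{neighbourhood of $o_C$} is a subset of $\cM$ on which $|y^d|$ is small for generators $d$ of $C^\vee\cap\LL$.

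\subsection{The Discriminant}
For $y\in\cM$ consider the following homogeneous equations for $p\in\Lie T$, one for each $d\in\LL$ with $L_0\cdot d\geq0$:
\begin{equation}\label{eq:disc}
\prod_iD_i(p)^{D_i\cdot d}=0^{L_0\cdot d}\,y^d\prod_{a\ge1}L_a(p)^{L_a\cdot d}.
\end{equation}
Here $0^0=1$, and factors with negative exponent are to be moved to the other side. Let $\cM^\circ$ be the set of $y$ for which there is no solution $p\ne0$. It is Zariski open.

\begin{lemma}\label{lem:disc}
The set $\cM^\circ$ contains a neighbourhood of $o_C$ for each nef chamber $C$. It contains the locus of non-degenerate Laurent polynomials if $c=0$, and the locus of $\Delta$-regular hypersurfaces if $c=1$ and $L_0=0$.
\end{lemma}

\begin{proof}
For $p\ne0$, the cone spanned by the $D_i$ with $D_i(p)=0$ is disjoint from the open cone $C$. So some non-zero $d\in C^\vee\cap\LL$ is non-positive on it, and the left side of \eqref{eq:disc} for this $d$ does not vanish at $p$. The first claim follows by compactness of the unit sphere.

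Let $b_i$ be the image of the $i$th basis vector in $\Z^n/\LL$. Let $\Delta$ be the convex hull of the $b_i$, and let $\sum a_ix^{b_i}$ represent $y$. Suppose that $p\ne0$ solves \eqref{eq:disc}. Put $v_i=D_i(p)/a_i$, and put $v_0=0$ if $c=0$ and $v_0=L_1(p)$ if $c=1$. Then $v$ satisfies the binomial equations of the affine toric variety of the vectors $(b_i,1)$ and $(0,1)$. So $v$ is supported on a face of $\Delta$, where it is proportional to $(x^{b_i})$ for some $x$. Since $\sum D_i(p)b_i=0$, the point $x$ is critical for the face polynomial. If the face is $\Delta$ itself, then $c=1$, and $\sum D_i(p)=L_1(p)$ says that the critical value is $1$.
\end{proof}

\section{Localization}\label{sec:loc}

Let $W$ be an orbifold whose coarse space is projective over an affine variety. Let a torus act on $W$ with proper fixed locus, and let $\upsilon$ be an element of its Lie algebra on which no non-trivial character vanishes. We evaluate all equivariant parameters at $\upsilon$. The equivariant Chen--Ruan cohomology of $W$ then becomes the Chen--Ruan cohomology $H$ of the fixed locus.

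Let $\Omega^\tw$ and $M^\tw$ refer to the theory of the fixed locus twisted by the inverse Euler class of the normal bundle. This is a direct sum over the fixed components, and it has the same pairing $\eta$ as the theory of $W$. The coefficients of $M^W$ are rational in $z$, and we expand them at $z=0$.

\begin{proposition}\label{prop:loc}
There are power series $\hat\tau\in H$ and $A\in\operatorname{End}(H)[\![z]\!]$ in $q$ and $\tau$, equal to $\tau$ and the identity at $q=0$, such that $A$ is an isometry and
\[
M^W(\tau)=M^\tw(\hat\tau)A,\qquad\qquad
\Omega^W_\tau=A^*\big((\bx+z)\cdot\Omega^\tw_{\hat\tau}\big),\quad\text{where }\bx=-zA\one .
\]
\end{proposition}

\begin{proof}
We give the argument because one-dimensional orbits need not be isolated. Apply virtual localization \cite{GP}. Call a component of a fixed stable map \emph{moving} if it does not map to the fixed locus. It is rational and has at most two special points. The connected components of the union of the other components are the \emph{vertex curves}.

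The smoothing of a node between a vertex curve and a moving component has non-zero weight. Such nodes therefore persist along each component of the fixed moduli space. By the splitting axiom, the contribution of that component factorizes at each such node, with the factor $\eta^{-1}/(-\psi'-\psi'')$. Here the $\psi$-classes are those of the coarse curves. A vertex curve contributes the twisted virtual class.

Consider $J=-zM^W\one$ first. Let $\bt(z)-\tau$ be the contribution of the loci where the first marked point lies on a moving component. It is a power series in $z$. On the other loci this point lies on a vertex curve, and the remaining markings and trees attached to that curve add up to insertions of $\bt(\psi)$. Thus $J$ is the point of the twisted Givental cone with parameter $\bt$. The ruling of that cone \cite{CG} gives $J=M^\tw(\hat\tau)\bx$ with $\bx\in zH[\![z]\!]$. Differentiating in $\tau$ gives the first formula, with $Av=\partial_v\bx-z^{-1}\partial_v\hat\tau\star\bx$. It follows that $\bx=-zA\one$.

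Now consider $\Omega^W_{\tau;g,n}$. The map to $\Mbar_{g,n}$ contracts all moving components. The vertex curves which are not contracted form the vertices of a stable graph. The rest of the curve consists of rational trees of three kinds.
\begin{itemize}
\item Trees attached at one node and carrying none of the $n$ markings. Together with the $\tau$-markings they insert $\bt(\psi)$.
\item Trees attached at one node and carrying one marking, with class $v$. Together with the case where the marking lies on the vertex curve, they insert $\partial_v\bt(\psi)$.
\item Trees attached at two nodes. They insert a bivector, independent of $g$ and $n$, which is a power series in the two $\psi$-classes.
\end{itemize}
At each vertex write $\bt=\hat\tau+(\bt-\hat\tau)$ and pass from descendants to ancestors at $\hat\tau$. This replaces an insertion $f$ by $[M^\tw(\hat\tau)^{-1}f]_+$; the comparison of $\psi$-classes in \cite[Appendix 2]{CG} proves this for classes on $\Mbar_{g,n}$ as well as for their integrals. It turns $\bt-\hat\tau$ into $\bx+z$ and $\partial_v\bt$ into $Av$. So $\Omega^W_\tau$ is a sum over stable graphs with $(\bx+z)\cdot\Omega^\tw_{\hat\tau}$ at the vertices, $A$ on the legs, and some bivector $E(\psi',\psi'')$ on the edges.

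Pull this sum back to a separating boundary divisor. By excess intersection, the result is $\Omega^W_\tau\otimes\Omega^W_\tau$ contracted with
\[
B=\big(A(\psi')^{-1}\otimes A(\psi'')^{-1}\big)\big(\eta^{-1}-(\psi'+\psi'')E\big).
\]
By the gluing axiom it is also the contraction with $\eta^{-1}$. Now $\Omega^W_{\tau;0,n}(f,v,\one,\dots,\one)=\eta(f(\psi_1),v)$, and $\psi_1^m\ne0$ for $m\le n-3$. Taking both sides of the divisor of this form, with $n$ large, gives $B=\eta^{-1}$. Hence $A$ is an isometry and $E$ is given by \eqref{eq:edge}.
\end{proof}

The first formula is a Birkhoff factorization, so it determines $A$. It also shows that $A$ intertwines the two quantum connections, including the Novikov directions.

\section{A Fano Orbifold Containing Every Model}\label{sec:W}

\subsection{The Construction}
Let $m_0$ be a common multiple of the orders of the stabilizers in all the $X_C$. We make the following choices, in this order.
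\begin{enumerate}
\item An integer $k$ which is at least the rank of $T$ and at least the number of nef chambers.
\item A prime $N>\max(\delta,k+1)$. Put $\omega=e^{2\pi\iu/N}$.
\item General $\theta_1,\dots,\theta_k\in m_0\LL^\vee$, and $\theta_0=-\theta_1-\dots-\theta_k$. For small $\epsilon>0$ the point $\sum D_i-\epsilon\theta_j$ lies in a nef chamber $C_j$. We require every nef chamber to occur, which is an open condition.
\item A large multiple $N'$ of $Nm_0$. Note that $\prod_{l\in\Z/N'}\omega^l=1$.
\end{enumerate}
Let $T_W=T\times(\C^\times)^{c+1}\times(\C^\times)^N$. Denote the new basic characters by $E_a$ and $P_\nu$, with $\nu\in\Z/N$. Consider the vector space with the following co-ordinates, where $l\in\Z/N'$ and $0\le j\le k$. The last row defines a diagonal vector field $\upsilon$.
\[
\begin{array}{c|ccccc}
\text{co-ordinate}&x_i&u_a\ (a\ge0)&u_{a,l}\ (a\ge0)&w_{a,l}\ (a\ge1)&v_{\nu,j}\\ \hline
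\text{character}&D_i&E_a&\xi_a:=L_a+E_a&0&P_\nu+\theta_j\\
\text{weight of }\upsilon&0&0&\omega^l&-\omega^l&j\omega^\nu
\end{array}
\]
Impose the $\upsilon$-invariant equations
\begin{equation}\label{eq:W}
u_a\,s_a(x)=\sum_lu_{a,l}\,w_{a,l}\qquad(1\le a\le c),
\end{equation}
which have weights $\xi_a$. The sum of the characters of the co-ordinates, minus the weights of the equations, is
\[
\rho=\sum_{a\ge0}n_a\xi_a+(k+1)\sum_\nu P_\nu,\qquad n_0=N'+1,\quad n_a=N'\ \ (a\ge1).
\]
Let $W$ be the quotient by $T_W$ of the $\rho$-semistable solutions of \eqref{eq:W}. The closure of the flow of $\upsilon$ is a torus acting on $W$.

\begin{lemma}\label{lem:W}
The character $\rho$ lies inside a chamber, whose closure contains $\xi_0,\dots,\xi_c$. On the corresponding toric orbifold $\xi_1,\dots,\xi_c$ are globally generated. The stack $W$ is a smooth orbifold with $c_1(W)=\rho$, and it is proper over the affine space with co-ordinates $w_{a,l}$.
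\end{lemma}

\begin{proof}
At a semistable point, some $v_{\nu,j}$ is non-zero for each $\nu$, and $u_a$ or some $u_{a,l}$ is non-zero for each $a$. Moreover $K=\cone(D_i:x_i\ne0)$ contains a point
\begin{equation}\label{eq:level}
\sum_{a\ge0}\mu_aL_a-(k+1)\sum_\nu\theta^{(\nu)} .
\end{equation}
Here $\theta^{(\nu)}$ is in the convex hull of the $\theta_j$ with $v_{\nu,j}\ne0$. The coefficient $\mu_a\in[0,n_a]$ is $0$ if $u_a=0$, and is $n_a$ if all $u_{a,l}$ vanish. These conditions are also sufficient. We claim:
\begin{equation}\label{eq:claim}
\text{if $u_{a,l}=0$ for all $l$, then $x$ is $L_a$-semistable.}
\end{equation}
Indeed, $K$ meets the closure of a nef chamber in a face. So if $L_a\notin K$, the polyhedron $L_a+\cone(L_0,\dots,L_c)$ is disjoint from $K$, and hence at positive distance from it. For large $N'$ this contradicts \eqref{eq:level}.

Suppose that a semistable point has infinite stabilizer. Let $\Sigma$ be spanned by the $D_i$ with $x_i\ne0$, and by the $L_a$ for which both $u_a$ and some $u_{a,l}$ are non-zero. Let $\sim$ be the equivalence relation generated by declaring $j\sim j'$ when $v_{\nu,j}v_{\nu,j'}\ne0$ for some $\nu$. Then $\Sigma$ and the differences $\theta_j-\theta_{j'}$ with $j\sim j'$ span a proper subspace $\Sigma'\subset\LL^\vee_\Q$. Choose $j_\nu$ with $v_{\nu,j_\nu}\ne0$. By \eqref{eq:level} and \eqref{eq:claim} we have $\sum_\nu\theta_{j_\nu}\in\Sigma'$.

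There are finitely many possibilities for $\Sigma$, $\sim$ and $(j_\nu)$, independently of $N'$. As the $\theta_j$ are general, $\sum_\nu\theta_{j_\nu}$ must be a formal linear combination of $\sum_j\theta_j$ and these differences. An equivalence class with $m$ elements therefore contains $j_\nu$ for exactly $Nm/(k+1)$ values of $\nu$. Since $N$ is prime to $k+1$, there is only one class. But then the differences span $\LL^\vee_\Q$, a contradiction. So $\rho$ lies inside a chamber.

The statements about $\xi_a$ follow from \eqref{eq:claim} and Assumption \ref{ass}. For smoothness, the $a$th equation has a non-zero derivative in some $w_{a,l}$ unless all $u_{a,l}$ vanish. For the remaining $a$ we have $u_a\ne0$ and $s_a(x)=0$, and the $ds_a$ are independent by \eqref{eq:claim} and Bertini's theorem. Finally, the characters of the co-ordinates other than $w_{a,l}$ lie in an open half-space, which gives properness.
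\end{proof}

Let $F_j\subset W$ be the locus where all co-ordinates other than $x_i$, $u_a$ and $v_{\nu,j}$ vanish. There \eqref{eq:level} equals $N'\sum D_i+L_0-N(k+1)\theta_j$, which lies in $C_j$. Hence
\[
F_j=Y_{C_j}.
\]
At a fixed point of $W$, the weights of $\upsilon$ on the line bundles given by characters of $T_W$ form an element of $\Lie T_W$. This element determines which co-ordinates can be non-zero. In particular $F_j$ is exactly the part of the fixed locus where $P_\nu$ has weight $-j\omega^\nu$, and $E_a$ and the characters of $T$ have weight zero.

\subsection{Gromov--Witten Theory of $W$}
Let $\LL_W=\LL\oplus\Z^{c+1}\oplus\Z^N$. We write degrees as $\beta=(d,e,\kappa)\in\LL_W\otimes\Q$, and put $q^\beta=q^dt^er^\kappa$. A curve of degree $d$ in $F_j$ has degree $\beta(d)=(d,0,\kappa)$ with $\kappa_\nu=-\theta_j\cdot d$. We introduce one more variable $\eps$ and use $\eps^{\xi_0\cdot\beta}q^\beta$ as the Novikov monomial. By Lemma \ref{lem:W} only non-negative powers of $\eps$ occur. Series in $\eps$ may involve fractional powers with a fixed denominator.

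Let $I_W$ be the series \eqref{eq:I} for $W$. It has a factor $\langle\chi;\chi\cdot\beta\rangle$ for the equivariant class $\chi$ of each co-ordinate, and a factor $\prod_{b=1}^{\xi_a\cdot\beta}(\xi_a-bz)$ for each equation. We use the following mirror theorem: for the zero locus of convex line bundles on a semi-projective toric stack, $-z$ times this series lies on the Givental cone. It combines the equivariant twisted mirror theorem \cite[\S\S4--5]{CCIT} with the functoriality of virtual classes \cite{KKP}, and it holds equivariantly for any torus preserving the equations.

Since $\rho\cdot\beta>0$ for all non-zero degrees which occur, homogeneity gives $I_W=\one-\tau_W/z+O(z^{-2})$. Here $\tau_W$ is a polynomial with values in classes of degree less than $1$. Thus
\begin{equation}\label{eq:mirror}
I_W=M^W(\tau_W)\one .
\end{equation}

\begin{lemma}\label{lem:poly}
Every Taylor coefficient of $\Omega^W_{\tau;g,n}$ at $\tau=\tau_W$ is a polynomial in the Novikov monomials.
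\end{lemma}

\begin{proof}
The moduli spaces of stable maps are proper over $\C^{cN'}$, on which $\upsilon$ has non-zero weights. After multiplication by the Euler class of $\C^{cN'}$, the Gromov--Witten class of degree $\beta$ with insertions $\alpha_i$ is therefore polynomial in the equivariant parameters. Its degree is $cN'+\sum\deg\alpha_i+(g-1)\dim W-\rho\cdot\beta$. Each insertion of $\tau_W$ at a forgotten point lowers this further. So only finitely many terms are non-zero.
\end{proof}

For a character $\chi$ of $T_W$ put $\tilde\chi=\chi+\partial_\chi\tau_W$. The ratio of two terms of $I_W$ is a product of linear factors and their inverses, so $I_W$ satisfies the usual hypergeometric differential equations. By \eqref{eq:mirror} their symbols vanish in the quantum ring at $\tau_W$. Omitting tildes, we obtain
\begin{gather}
\prod_j(P_\nu+\theta_j+j\omega^\nu)=r_\nu,\qquad
E_0\prod_l(\xi_0+\omega^l)=\eps t_0,\qquad
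E_a\prod_l(\xi_a+\omega^l)=t_a\xi_a\quad(a\ge1),\label{eq:rel1}\\
\prod_iD_i^{D_i\cdot d}\prod_{a\ge0,\,l}(\xi_a+\omega^l)^{L_a\cdot d}\prod_{\nu,j}(P_\nu+\theta_j+j\omega^\nu)^{\theta_j\cdot d}=\eps^{L_0\cdot d}q^d\prod_{a\ge1}\xi_a^{L_a\cdot d},\label{eq:rel2}
\end{gather}
with the same range of $d$ and the same convention on exponents as in \eqref{eq:disc}.

\subsection{Symmetries}\label{sec:sym}
Let $H_\beta\subset H$ be the part supported on the sector of $\one_\beta$. A character $\chi$ of $T_W$ acts on $q^\beta$ by $e^{2\pi\iu\chi\cdot\beta}$, and on $H_\beta$ by the inverse of this number. This Galois action preserves Gromov--Witten theory \cite[\S2.2]{Ir1} and $\tau_W$. Its invariants form a free $\C[\LL_W]$-module $\bH=\sum_\beta q^\beta H_\beta$. In a basis of $\bH$, only integral powers of $q$ occur in $\Omega^W_{\tau_W}$, in $M^W(\tau_W)$ and in $A$.

Let $\sigma$ be the automorphism of $W$ whose pull-back lowers the indices $l$ and $\nu$ by one. It multiplies the value at $\upsilon$ of each equivariant parameter by $\omega^{-1}$. So
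\[
\Theta=e^{2\pi\iu\deg/N}\sigma^*
\]
is well defined on $H$. We extend it to series by giving $z$ and $\eps$ degree $1$, and $q^\beta$ degree $(\rho-\xi_0)\cdot\beta$. It has finite order and preserves $\bH$. On integral monomials it fixes $q^d$ and $t_a$, and sends $r_\nu$ to $\omega^{k+1}r_{\nu-1}$. By homogeneity $\Theta$ commutes with $M^W(\tau_W)$, and hence with $A$ at $\tau=\tau_W$.

Let $\alpha$ be a class on the sector of $F_j$ given by $d\in m_0^{-1}\LL$, and let $\deg\alpha$ be its degree in $H^*_\CR(F_j)$. Then
\begin{equation}\label{eq:Theta}
\Theta\big(q^{\beta(d)}\alpha\big)=e^{2\pi\iu\deg\alpha/N}q^{\beta(d)}\alpha .
\end{equation}
Indeed, $\sigma$ fixes $\beta(d)$ and acts trivially on $F_j$. Both $(\rho-\xi_0)\cdot\beta(d)$ and the age of the normal bundle are multiples of $N$, by our choice of $\theta_j$ and $N'$.

\section{The Expansion at a Fixed Component}\label{sec:exp}

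Fix $j$, and write $F=F_j$, $C=C_j$ and $H_F=H^*_\CR(Y_C)$. We grade series with values in $H_F$ by the degree in $H_F$ and $\deg z=\deg\eps=1$. \emph{From now on $q$ has degree zero.} A series has \emph{order $\ge s$} if all its terms have degree at least $s$; its part of degree $s$ is then its \emph{leading term}. A CohFT is \emph{filtered} if $\Omega_{g,n}$ raises degree by at least $(g-1)\delta$. In series attached to $Y_C$ we read $y^d$ as $\eps^{L_0\cdot d}y^d$, which makes them homogeneous.

The twisting class on genus-$g$ stable maps of degree $d$ to $F$ is $\mathbf e^{g-1}\mathbf b^d$ plus classes of positive degree. Here $\mathbf e$ is the product of the normal weights, and
\[
\mathbf b^d=\prod_\nu\prod_{j'\ne j}\big((j'-j)\omega^\nu\big)^{-(\theta_{j'}-\theta_j)\cdot d}.
\]
The directions $u_{a,l}$ contribute nothing to this constant, because $\prod_l\omega^l=1$. So the twisted theory, shifted by any element of order $\ge1$, is filtered. Its leading term is $\mathbf e^{g-1}$ times the theory of $Y_C$ with Novikov variables $q^{\beta(d)}\mathbf b^d$. In the same way $M^\tw$ preserves order, and the twisted pairing has leading term $\mathbf e^{-1}$ times the Poincar\'e pairing.

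Let $h_\nu\in\C[\![r_\nu]\!]$ be the root of $\prod_{j'}(h_\nu+j'\omega^\nu)=r_\nu$ with $h_\nu(0)=-j\omega^\nu$. Define $\varphi\in\C[\![r]\!]$ by $\varphi(0)=0$ and $r_\nu\partial_{r_\nu}\varphi=h_\nu+j\omega^\nu$. Put
\[
\lambda=-\sum_{a\ge1}L_a\log(1-t_a)-\sum_\nu\sum_{j'\ne j}(\theta_{j'}-\theta_j)\log\frac{h_\nu+j'\omega^\nu}{(j'-j)\omega^\nu}
\]
and
\begin{equation}\label{eq:y}
y^d=q^{\beta(d)}\mathbf b^de^{\lambda\cdot d}=q^d\prod_{a\ge1}(1-t_a)^{-L_a\cdot d}\prod_{\nu,j'}(h_\nu+j'\omega^\nu)^{-\theta_{j'}\cdot d}.
\end{equation}
Let $\hat\tau_F$ and $\bx_F$ be the $H_F$-components of the series of Proposition \ref{prop:loc} at $\tau=\tau_W$.

\begin{proposition}\label{prop:lead}
The series $\hat\tau_F-\varphi\one$ and $\bx_F$ have order $\ge1$. Their leading terms are
\[
\eps t_0\one+\lambda+\tau_C'(y)\qquad\text{and}\qquad-z\,\mathfrak a f_C(y)\one,
\]
where $\mathfrak a$ is a unit of $\C[\![t,r]\!]$. The CohFT $\Omega^F=(\bx_F+z)\cdot\Omega^\tw_{\hat\tau_F}$ is filtered, with leading term
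\[
\mathbf e^{g-1}(\mathfrak af_C)^{2-2g-n}\,\Omega^{Y_C}_{g,n}.
\]
\end{proposition}

\begin{proof}
The classes of $u_a$ and $v_{\nu,j}$ vanish on $F$. So a term of $I_W$ survives on $F$ only if $\beta=\beta(d)+(0,e,\kappa)$, where $d$ occurs in \eqref{eq:I} and $e_a,\kappa_\nu\in\Z_{\ge0}$. Write $\chi^{(d)}=\chi-(\chi\cdot d)z$. Summing over $e$ and $\kappa$ gives
\[
I_W|_F=\sum_d\eps^{L_0\cdot d}q^{\beta(d)}I_d\,B_d\prod_{a\ge0}U_a\big(L_a^{(d)}\big)\prod_\nu\Phi_\nu\big((\theta_{j'}-\theta_j)^{(d)}\big).
\]
Here $B_d$ is the product of $\langle\chi;\chi\cdot\beta(d)\rangle$ over the normal directions. It has order $\ge0$ and leading term $\mathbf b^d$. The other factors are
\begin{gather*}
U_0(\ell)=\sum_{e\ge0}\prod_{b=1}^e\frac{\eps t_0}{-bz\prod_l(\omega^l+\ell-bz)},\qquad
U_a(\ell)=\sum_{e\ge0}\prod_{b=1}^e\frac{t_a(\ell-bz)}{-bz\prod_l(\omega^l+\ell-bz)}\quad(a\geq1),\\
\Phi_\nu(\varrho)=\sum_{\kappa\ge0}\prod_{b=1}^\kappa\frac{r_\nu}{\prod_{j'}(\gamma_{j'}-bz)},\qquad\text{with }\gamma_{j'}=(j'-j)\omega^\nu+\varrho_{j'}\text{ and }\varrho_j=0 .
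\end{gather*}
The arguments $\ell$ and $\varrho_{j'}$ have degree $1$. So $U_0$ and $U_a$ have order $\ge0$, with leading terms $e^{-\eps t_0/z}$ and $(1-t_a)^{\ell/z-1}$.

Drop the index $\nu$ for a moment. We have $\prod_{j'}(\gamma_{j'}-zr\partial_r)\Phi=r\Phi$. Hence $G=-zr\partial_r\log\Phi$ satisfies $\prod_{j'}(\gamma_{j'}+G-zr\partial_r)1=r$. Solving for the coefficient of $r^m$ requires division only by $\prod_{j'\ne j}(\gamma_{j'}-mz)$. So $G$ is a power series in $r$, $\varrho$ and $z$. Its value $G_0$ at $z=0$ satisfies $\prod_{j'}(G_0+\gamma_{j'})=r$. Differentiating this equation gives
\[
\partial G_0/\partial\varrho_{j'}=-r\partial_r\log(1+G_0/\gamma_{j'})\qquad(j'\ne j).
\]
At $\varrho=0$ we have $G_0=h_\nu+j\omega^\nu$. Integrating in $r$, we find
\[
\sum_\nu\log\Phi_\nu=-\frac\varphi z+\sum_\nu\sum_{j'\ne j}\frac{\varrho_{j'}}z\log\frac{h_\nu+j'\omega^\nu}{(j'-j)\omega^\nu}+(\text{a series in }r)+(\text{order}\ge1).
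\]
By \eqref{eq:y}, it follows that $e^{\varphi/z}I_W|_F$ has order $\ge0$ and leading term $\mathfrak a\,e^{-(\eps t_0+\lambda)/z}I_C(y)$.

Put $\hat\tau'=\hat\tau_F-\varphi\one$. By \eqref{eq:mirror}, Proposition \ref{prop:loc} and the string equation, $-ze^{\varphi/z}I_W|_F=M^\tw(\hat\tau')\bx_F$. The part with non-negative powers of $z$ reads
\[
\big[-ze^{\varphi/z}I_W|_F\big]_+=\hat\tau'+\bx_F+\big[(M^\tw(\hat\tau')-1)(\bx_F+z)\big]_+ .
\]
This determines $\hat\tau'$ and $\bx_F$ by induction on the Novikov degree. The induction shows that they have order $\ge1$, and that their leading terms are the unique solution of the leading part of the equation. The stated terms solve it, because $[-zM(\tau)\one]_+=-z+\tau$. The last assertion follows from the string, divisor and dilaton equations.
\end{proof}

\section{The Global Wave Function}\label{sec:global}

\subsection{Splitting Off a Summand}
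Let $R(h)=\prod_{j=0}^k(h+j)$, and put
\[
S=\cM^\circ\times S',\qquad S'=\big\{(t_0,\dots,t_c,h):\ t_a\ne0,\ \ t_a\ne1\text{ for }a\ge1,\ \ R(h)R'(h)\ne0\big\}.
\]
Map $S$ to $\Spec\C[\LL_W]$ by
\begin{equation}\label{eq:S}
r_\nu=\omega^{\nu(k+1)}R(h),\qquad q^d=y^d\prod_{a\ge1}(1-t_a)^{L_a\cdot d}\prod_j(h+j)^{N\theta_j\cdot d}.
\end{equation}
By Lemma \ref{lem:poly}, the pull-back $\bH_S$ of $\bH$ carries the quantum product, the connection and the CohFT of $W$, with coefficients in $\cO_S[\![\eps,\tau-\tau_W]\!]$. The image of $S$ is fixed by $\Theta$, so $\Theta$ acts $\cO_S$-linearly.

Let $Z\subset S\times\Lie T_W$ be defined by \eqref{eq:rel1} and \eqref{eq:rel2} at $\eps=0$. Write $p$ for the component in $\Lie T$. Let $Z_0$ be the section given by $p=0$, $E_a=0$, $P_\nu=\omega^\nu h$.

\begin{lemma}\label{lem:sep}
The set $Z\setminus Z_0$ is closed.
\end{lemma}

\begin{proof}
It is constructible, so we may use the classical topology. Suppose that a sequence in $Z\setminus Z_0$ converges to a point of $Z_0$ over $(y,t,h)\in S$. Far along the sequence, \eqref{eq:rel1} gives $E_0=0$ and
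\[
\xi_a=\big(1+o(1)\big)L_a(p)/(1-t_a)\qquad(a\ge1).
\]
If $p=0$, then every $E_a$ vanishes, and $P_\nu=\omega^\nu h$ because $R'(h)\neq0$. This is excluded, so $p\ne0$. Pass to a subsequence along which $p/|p|$ converges. Divide \eqref{eq:rel2} by the appropriate power of $|p|$ and take the limit. By \eqref{eq:S}, the limit of $p/|p|$ solves \eqref{eq:disc}. This contradicts $y\in\cM^\circ$.
\end{proof}

At $\eps=0$ and $\tau=\tau_W$, the joint spectrum of the elements $\tilde\chi$ lies in $Z$. By Lemma \ref{lem:sep}, its part in $Z_0$ is cut out by an idempotent of the quantum ring, regular on all of $S$. This lifts uniquely to an idempotent $\mathfrak e$ over $\cO_S[\![\eps,\tau-\tau_W]\!]$.

Regard $\mathfrak e$ as a vector field in the $\tau$-directions, and let $\mathcal D=-z\nabla_{\mathfrak e}$. Then $\mathcal D^2\equiv\mathcal D$ modulo $z$. Choose polynomials $p_m(X)$ congruent to $0$ modulo $X^m$ and to $1$ modulo $(X-1)^m$. The $z$-adic limit
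\[
\pi=\lim_{m\to\infty}p_m(\mathcal D)
\]
is a projector on $\bH_S[\![\eps,\tau-\tau_W,z]\!]$. It does not depend on $j$.

To compare with \S\ref{sec:exp}, restrict the Novikov ring of $W$ to $r_\nu=\omega^{\nu(k+1)}r$, choosing logarithms for the fractional powers. The result is a completed monoid algebra $\Lambda$, which is a local domain. Let $\mathbb K$ be its fraction field. For each $j$ we embed $\C(S)$ in $\mathbb K$, taking for $h$ the root of $R(h)=r$ with $h(0)=-j$. Then $h_\nu=\omega^\nu h$, and \eqref{eq:S} agrees with \eqref{eq:y}.

\begin{lemma}\label{lem:pi}
Under the $j$th embedding, $\pi=A^{-1}\operatorname{pr}_FA$, where $\operatorname{pr}_F$ is the projection onto $H_F$ and $F=F_j$.
\end{lemma}

\begin{proof}
The projector $\pi'=A^{-1}\operatorname{pr}_FA$ commutes with $\nabla$. Its value at $z=0$ therefore commutes with all quantum multiplications, and so it is multiplication by an idempotent $\mathfrak e'$. The other fixed components give idempotents in the same way.

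We show that $\mathfrak e'=\mathfrak e$. It suffices to do so at $\eps=0$ and $\tau=\tau_W$. On the image of $\mathfrak e'$, the operator $\tilde\chi\star$ is conjugate to twisted multiplication by $\chi|_F+\partial_\chi\hat\tau_F$. By Proposition \ref{prop:lead} and the definition of $\varphi$, this element is the value of $\chi$ on $Z_0$ plus a series of order $\ge1$. At $\eps=0$ such a series acts nilpotently. On the summand of any other fixed component, some $\tilde\chi-\chi(Z_0)$ is invertible. Indeed this holds modulo the maximal ideal of $\Lambda$, since the weights at that component differ from those at $F$. Hence $\mathfrak e'=\mathfrak e$.

Now $\mathcal D$ commutes with $\pi'$ and is congruent to it modulo $z$. So $p_m(\mathcal D)\to\pi'$.
\end{proof}

Set $\tau=\tau_W$ from now on. Since $\cO_S$ embeds in $\mathbb K$, Lemma \ref{lem:pi} shows that $\pi$ is $\cO_S[\![\eps,z]\!]$-linear, flat and self-adjoint, and that it commutes with $\Theta$. Its image $\sF'$ is locally free over $\cO_S[\![\eps,z]\!]$.

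Let $V$ and $V''$ be algebraic frames of $\sF'$ and $\ker\pi$, over $\cO_S[\![\eps]\!]$. Transform $\Omega^W_{\tau_W}$ to the frame $V\oplus V''$. For $n\ge1$, let $\Omega'^V_{g,n}$ be the restriction of the result to $V^{\otimes n}$. The graph sum is finite, so \emph{the coefficients of $\Omega'^V_{g,n}$ are regular functions}. By Proposition \ref{prop:loc} and Lemma \ref{lem:pi}, for every $j$ we have
\begin{equation}\label{eq:block}
\Omega'^V_{g,n}=\big((A|_V)^*\Omega^{F_j}\big)_{g,n}\qquad(n\ge1)
\end{equation}
under the $j$th embedding.

\subsection{The Associated Graded Object}
By \eqref{eq:Theta}, the eigenvalues of $\Theta$ on $\sF'/(\eps,z)$ have the form $e^{2\pi\iu s/N}$ with $0\le s\le\delta$. Since $\delta<N$, the eigenvalue determines $s$. Zariski locally, choose a basis of $\sF'$ consisting of $\Theta$-eigenvectors, and give each vector the corresponding degree $s$. Together with $\deg\eps=\deg z=1$, this defines a filtration of $\sF'$ by order.

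Consider any eigenvector with eigenvalue $e^{2\pi\iu s/N}$, where $0\le s\le\delta$. The degrees of its terms are non-negative and congruent to $s$ modulo $N$. So it has order $\ge s$. It follows that the filtration is independent of the basis. Applied to $A$ and $A^{-1}$, the same remark shows that for every $j$
\[
A\colon\sF'\mathbin{\widehat\otimes}\mathbb K\longrightarrow H_F\otimes\mathbb K[\![\eps,z]\!]
\]
is an isomorphism of filtered modules.

Let $\sG=\gr\sF'$. It is a graded locally free $\cO_S[\eps,z]$-module. Each of the following structures is filtered, because it is so after applying $A$. Each therefore induces an algebraic structure on $\sG$.
\begin{itemize}
\item \emph{The pairing.} Under $\gr A$ it becomes $\mathbf e^{-1}$ times the Poincar\'e pairing.
\item \emph{The connection.} On $H_F$, the only term which could lower the order is the scalar $-z^{-1}\sum_\nu h_\nu\,d\log r_\nu$. It vanishes on $S$, since $\sum\omega^\nu=0$. By Proposition \ref{prop:lead} the leading term is $d-z^{-1}(d\tau_C\star{}+\eps\,dt_0)$. We add the closed scalar form $z^{-1}\eps\,dt_0$ to the connection on $\sG$. It then corresponds to the A-model connection.
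\item \emph{The section $\pi(\one)$.} Its leading term $\zeta$ corresponds to $\mathfrak af_C\one$. It vanishes nowhere, as it reduces to $\mathfrak e$ modulo $(\eps,z)$.
\item \emph{The classes $\Omega'^V$}, where $V$ is obtained by straightening a basis of eigenvectors. Straightening commutes with $\Theta$. So in \eqref{eq:block} the legs preserve order and the edges have order $\ge\delta-1$. Hence $\Omega'^V$ is filtered, and its leading term is
\begin{equation}\label{eq:gr}
\Omega^V=(\gr A)^*\big(\mathbf e^{g-1}(\mathfrak af_C)^{2-2g-n}\,\Omega^{Y_C}\big).
\end{equation}
\end{itemize}

So far $n\ge1$. The CohFT in brackets in \eqref{eq:gr} satisfies the dilaton equation
\[
p_*\Omega_{g,n+1}(\,\cdot\,,z\zeta)=(2g-2+n)\Omega_{g,n}.
\]
A change of frame preserves this equation: apply it at each vertex, and note that the insertion $z\zeta$ vanishes on $\Mbar_{0,3}$. We use the equation to define $\Omega^V_{g,0}$. This class is then regular and satisfies \eqref{eq:gr}. By \eqref{eq:gr} the $\Omega^V$ are compatible with changes of frame. They define an algebraic field theory $\Omega$ on $\sG$, independent of $j$.

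\subsection{Convergence}
The identities above hold in formal series. We now show that they hold analytically near the origin of the affine toric variety whose completed local ring is $\Lambda$.

Fix $j$. At the origin, the eigenvalues belonging to $F$ are separated from the others. So all coefficients of $\mathfrak e$ and $\pi$ are holomorphic on one neighbourhood $B$ of the origin, and $\pi=\operatorname{pr}_F$ at the origin. After shrinking $B$, the sections $\pi(\alpha)$, for $\alpha$ in a homogeneous basis of $H_F$, form a basis of eigenvectors. In the frame obtained from this basis, all $\Omega_{g,n}$ are holomorphic on $B$.

Let $z^{-1}\Gamma$ be the matrix of $\nabla_{\partial_\rho}$ on $\sG$ in this basis. It is holomorphic on $B$. Let $G$ be the matrix of $\gr A$. Being homogeneous, $G$ has finitely many coefficients as a polynomial in $\eps$ and $z$. They lie in $\Lambda$, and $G$ is the identity at the origin. The A-model connection matrix is $z^{-1}$ times a matrix independent of $z$. Flatness of $G$ therefore gives
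\[
\partial_\rho G=z^{-1}\big(G\,\Gamma-G_0\Gamma_0G_0^{-1}G\big),
\]
where the subscript $0$ means $z=0$.

This is an analytic system of Briot--Bouquet type. The derivation $\partial_\rho$ has positive eigenvalues on all non-constant monomials. The part of $G$ with eigenvalue $m$ is determined by the lower parts through $(m-\mathcal L)^{-1}$, where $\mathcal L$ is the linearization of the right side at the origin. This inverse is bounded for large $m$. So the formal solution $G$ converges, by the method of majorants.

It follows that $\mathfrak af_C$ and, by \eqref{eq:gr}, all the $\Omega^{Y_C}_{g,n}$ converge on one neighbourhood of the origin. Since $y^d$ is $q^{\beta(d)}$ times a convergent unit, we may use monomials in $y,t,r$ as co-ordinates there. The classes $\Omega^{Y_C}_{g,n}$ are series in $y$ alone, so they converge on a neighbourhood $U_C\subset\cM^\circ$ of $o_C$. This proves Theorem \ref{thm:main}(1).

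\subsection{Conclusion}
Put $\Psi=\mathbf e^{-1/2}\gr A$ and $\gamma=\mathbf e^{-1/2}\mathfrak a$. On a non-empty open subset of $U_C\times S'$, the map $\Psi$ identifies $\sG$ with the pull-back of the A-model TP structure. It takes $\zeta$ to $\gamma f_C\one$ and $\Omega_{g,n}$ to $(\gamma f_C)^{2-2g-n}\Omega^{Y_C}_{g,n}$. The function $\gamma$ depends only on the point of $S'$.

In particular $\nabla$ has no pole at $z=0$ in the directions of $S'$. Parallel transport along a path in $S'$ is thus a holomorphic isomorphism between the restrictions of $\sG$ to two slices $\cM^\circ\times\{\text{point}\}$. It multiplies $\zeta$ by a non-zero constant, and $\Omega_{g,n}$ by the $(2-2g-n)$th power of that constant. This is clear in the open set above. It holds on the product of $\cM^\circ$ with the universal cover of $S'$ by the identity theorem.

Fix a point of $S'$. Let $(\sF,\zeta,\Omega)$ be the restriction to the corresponding slice, with $\eps=1$. In the Calabi--Yau case the A-model does not involve $\eps$, and we set $\eps=0$ instead, which preserves the grading. Since $S'$ is connected, transport along a path gives the isomorphism $\Psi_C$ on a non-empty open subset of $U_C$, for every $C=C_j$.

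Finally, $\Psi_C$ solves a linear differential equation for each $z\ne0$. It therefore continues to the universal cover of $U_C$. Polynomiality in $z$ and the required identities persist by the identity theorem. This proves Theorem \ref{thm:main}. \qed

\section{Calabi--Yau Hypersurfaces}\label{sec:CY}

\subsection{The Conjecture}
Let $\Delta$ be a reflexive polytope whose non-zero lattice points $b_1,\dots,b_n$ generate the lattice. Let $\LL$ be the lattice of relations among them, and take $c=1$ and $L_0=0$. Assumption \ref{ass} holds by reflexivity. The $X_C$ with $C$ nef are the weak Fano toric orbifolds with fan polytope $\Delta$. As in \cite[\S8.2]{CI} we assume that some $Y=Y_{C_0}$ is a manifold, and that for some nef $C$ restriction maps $H^2_\CR(X_C)$ isomorphically onto the ambient part of $H^2_\CR(Y_C)$.

Let $\sF_{\rm B}$ be the residual B-model TP structure of Batyrev's mirror family, graded by the Hodge filtration. It is defined over the $\Delta$-regular locus $\cM^{\rm reg}$, which lies in $\cM^\circ$ by Lemma \ref{lem:disc}. Near $o_C$, the mirror isomorphism $\Mir_C$ identifies $\sF_{\rm B}$ with the ambient part of the A-model. It takes the residue volume form to a constant multiple of $f_C\one$ \cite[Theorem 6.9 and its proof]{Ir2}.

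Over a Zariski open set $\cM'\subset\cM^{\rm reg}$, this form and its derivatives generate $\sF_{\rm B}$, and $\sF_{\rm B}$ has a miniversal unfolding \cite{HM}. The conjecture states that \emph{the Fock sheaf of this unfolding has a global section which restricts near each $o_C$ to the Gromov--Witten wave function of $Y_C$}.

We use two facts from \cite[\S\S4--6]{CI}. The correlation functions of the Gromov--Witten wave function at the point $(\tau,-z\gamma\one)$ are the integrals of $\gamma^{2-2g-n}\Omega_{\tau;g,n}$. The transformation rule at a point depends only on the fibres $z^{-1}V[z^{-1}]$ of the two polarizations, and it is the integrated form of the action $A^*$.

\begin{lemma}\label{lem:cmp}
Over $\cM^{\rm reg}$ there is a graded, flat, orthogonal decomposition $\sF=\sF_{\rm B}\oplus\sF^\perp$, with $\zeta$ in $\sF_{\rm B}$. After changing signs if necessary, each $\Psi_C$ restricts to $\Mir_C$.
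\end{lemma}

\begin{proof}
The flat isometric embedding $\Psi_{C_0}^{-1}\Mir_{C_0}$ continues along all paths. It takes the volume form to a fixed multiple of $\zeta$. Both sections are single-valued and the first generates $\sF_{\rm B}$ generically, so the embedding is single-valued. For any $C$, the flat isometries $\Psi_C|_{\sF_{\rm B}}$ and $\Mir_C$ agree on the generator up to a constant. So they agree up to sign. Changing the signs of both $\Psi_C$ and $\gamma_C$ preserves Theorem \ref{thm:main}.
\end{proof}

Both summands are algebraic subbundles of $\sF$, since the first is generically spanned by derivatives of $\zeta$.

\begin{remark}\label{rem:toric}
In the toric setting of \cite[\S8.1]{CI} we have $c=0$ and $f_C=1$, and the B-model is generated by the section mirror to $\one$. The same proof identifies it with $\sF$. The integrals of $\Omega$ are then the correlation functions at $-z\zeta$ of the section in \cite[Theorem 1.4]{CI}. By Lemma \ref{lem:disc} they are regular at every non-degenerate Laurent polynomial, semisimple or not.
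\end{remark}

\subsection{Proof of Theorem \ref{thm:CY}(1)}
By hypothesis $\sF^\perp$ is generated in the single degree $\delta/2$. It therefore has a unique graded frame $V^\perp$. For a graded frame $V$ of $\sF_{\rm B}$, restrict $\Omega^{V\oplus V^\perp}$ to $V$ and integrate. When $V$ changes, the edge term \eqref{eq:edge} has no component in $V^\perp$. So we obtain holomorphic correlation functions along the section $-z\zeta$ which obey the transformation rule of $\sF_{\rm B}$. Near each $o_C$ they are those of the ambient Gromov--Witten wave function. It remains to show that they come from a section of the Fock sheaf.

Near a point of $\cM'$ choose a flat isotropic opposite filtration. It gives a homogeneous opposite module on the unfolding, and flat co-ordinates $t^\alpha$ of Euler weight $1-\deg\alpha$ \cite[\S5]{HM}. The co-ordinates of weight zero are co-ordinates on $\cM'$, and only $t^0$ has positive weight. The fibre co-ordinates $x^\alpha_l$, $l\ge1$, of \cite[\S4]{CI} have weight $1-l-\deg\alpha$. This is negative except for $x_1^0$.

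Call a local section of the Fock sheaf \emph{conformal} if its genus-$g$ potential is independent of $t^0$ and has weight $(g-1)(\delta-3)$. In genus one we apply this to the differential of the potential. The transformation rule between such opposite modules preserves conformality. Indeed the Yukawa coupling and the propagator are independent of $t^0$, and have weights $3-\delta$ and $\delta-3$.

For $g\ge2$, a conformal potential is a \emph{finite} sum of terms of the form
\[
(\text{function on }\cM')\cdot(\text{power of }x_1^0)\cdot(\text{monomial in the co-ordinates of negative weight}).
\]
In genus one we have a one-form on $\cM'$ plus a constant multiple of $d\log x_1^0$. The coefficients are partial derivatives along the section $-z\zeta$. Hence they are holomorphic linear combinations of finitely many correlation functions there.

The Gromov--Witten potentials have this form, by the dimension axiom and the string equation. So they converge, by Theorem \ref{thm:main}(1). They also satisfy the pole condition of \cite{CI}: a term with $n$ factors $x_l$, $l\ge2$, has a pole of order at most $2(2g-2+n)$ in $x^0_1$, while the discriminant is $(-x_1^0)^{\operatorname{rank}\sF_{\rm B}}$ and $\operatorname{rank}\sF_{\rm B}\ge2$.

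Let $U\subset\cM'$ be a connected open set carrying such an opposite module. Suppose that our correlation functions come from a conformal section over a non-empty open subset of $U$. The coefficients of that section then extend holomorphically to $U$. By the identity theorem, the extension satisfies the conditions defining the Fock space and has the given correlation functions. Starting near $o_{C_0}$, we obtain a local section near every point of the connected manifold $\cM'$. A section is determined by its correlation functions along $-z\zeta$. So these local sections glue, and the result is the Gromov--Witten wave function near each $o_C$.

The hypothesis holds for elliptic curves and K3 surfaces. For hypersurfaces in toric Fano manifolds it follows from the Lefschetz theorems. \qed

\subsection{Proof of Theorem \ref{thm:CY}(2)}
We have $H^1(Y)=0$. If $H^2(Y)$ is ambient, so is $H^4(Y)$ by hard Lefschetz, and part (1) applies. Suppose that $H^2(Y)$ is not ambient and that the conjectured section exists. Call a germ near $o_{C_0}$ \emph{single-valued} if it continues to a single-valued holomorphic object on a Zariski open subset of $\cM$. Write $\tau=\tau_{C_0}$ and $f=f_{C_0}$.

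\medskip\noindent
\emph{Step 1: the genus-one obstruction.}
Let $H^\perp$ be the orthogonal complement of the ambient classes. It has parts $H_1^\perp$ and $H_2^\perp$ of degrees $1$ and $2$, and the part $H^3(Y)$. Let $K\colon H_1^\perp\to H_2^\perp$ be quantum multiplication by $d\tau$. Let $K_\chi$ be its value on $\partial_\chi$, for an ample class $\chi\in C_0$. By hard Lefschetz, $\det K_\chi\neq0$ at $o_{C_0}$. We claim that $d\log\det K_\chi$ is single-valued.

Choose algebraic graded frames $V$ and $V^\perp$ of the two summands over a Zariski open set. On the even part of $V^\perp$, the map $\Psi_{C_0}$ has a matrix
\[
\begin{pmatrix}P&zQ\\0&P'\end{pmatrix}.
\]
On the odd part it is independent of $z$. The one-form $\int\Omega_{1,1}^{V\oplus V^\perp}(-z\nabla\zeta)$ is rational, by Theorem \ref{thm:main}. The conjectured section, presented in the frame $V$ and pulled back along $-z\zeta$, gives another single-valued one-form in genus one.

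Near $o_{C_0}$, both forms are computed from Gromov--Witten theory by the Feynman rule. They differ only by the loop whose edge lies in $H^\perp$. By \eqref{eq:edge} this loop contributes $-\frac12\operatorname{tr}(QP'^{-1}K)$, which is therefore single-valued.

The connection and the pairing are rational in the frame $V^\perp$. So each of
\[
P^{-1}dP+P^{-1}QP'^{-1}KP,\qquad P'^{-1}KP,\qquad\det P\det P'
\]
is rational. Modulo rational forms we get $\operatorname{tr}(QP'^{-1}K)\equiv-d\log\det P\equiv\frac12d\log\det K_\chi$. This proves the claim.

For a series in $y$, let a superscript $0$ denote the sum of the terms with $L_1\cdot d=0$. It is obtained by replacing $y^d$ by $s^{L_1\cdot d}y^d$ and averaging over a small circle in $s$. For $y$ in a Zariski open set, all small circles avoid any given hypersurface. So this operation preserves single-valuedness, and it also preserves rationality. Thus $d\log\det K^0_\chi$ is single-valued.

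\medskip\noindent
\emph{Step 2: reduction to curves.}
By \cite[\S4.4]{Bat}, $H^2(Y)$ is spanned by the components of the toric divisors on $Y$. Only the divisors $D_b$ with $b$ interior to a two-dimensional face $\Gamma$ of $\Delta$ can be reducible. Such a divisor has $\ell_\Gamma$ components $S_{b,m}$, where $\ell_\Gamma$ is the lattice length of the dual edge. The morphism given by $L_1$ contracts $S_{b,m}$ to a point depending only on $(\Gamma,m)$, and these points are distinct. The differences $S_{b,m}-S_{b,1}$ with $m\geq2$ form a basis of $H_1^\perp$. By assumption, some face with an interior lattice point has $\ell_\Gamma\ge2$.

Only contracted curves contribute to $K^0_\chi$. So the coupling $(\partial_\chi\tau\star S_{b,m},S_{b',m'})^0$ vanishes unless the two surfaces lie over the same point. In that case it is independent of $m$, because deformations of $Y$ permute the $\ell_\Gamma$ points transitively. Let $\mathsf Y_\Gamma$ be the matrix $(\partial_\chi\tau\star D_b,D_{b'})^0$, with $b,b'$ interior to $\Gamma$. Then
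\[
\det K^0_\chi=\text{const}\cdot\prod_\Gamma(\det\mathsf Y_\Gamma)^{\ell_\Gamma-1}.
\]

Represent $y$ by a Laurent polynomial $\mathcal W=\sum a_bx^b$, with face polynomials $\mathcal W_\Gamma$. In \eqref{eq:I}, a term with $L_1\cdot d=0$ contributes to $z^{-1}$ only if exactly one $D_{b'}\cdot d$ is negative. Summing these terms gives
\[
f^0=1,\qquad\tau^0=\sum_{b'}D_{b'}\operatorname{CT}_{b'}\log\big(\mathcal W/x^{b'}\big).
\]
Here $\operatorname{CT}_{b'}$ is the constant term of the expansion about the monomial $a_{b'}x^{b'}$. It involves only the smallest face containing $b'$. The classes $D_{b'}$ with $b'$ interior to a facet vanish on $Y$. So for $b$ interior to $\Gamma$ we have
\[
a_b\frac{\partial\tau^0}{\partial a_b}=\sum_{b'\text{ interior to }\Gamma}(\Pi_\Gamma)_{bb'}D_{b'},\qquad(\Pi_\Gamma)_{bb'}=\operatorname{CT}_{b'}\frac{a_bx^b}{\mathcal W_\Gamma}.
\]
By Theorem \ref{thm:main}, the Yukawa couplings $f^2(\partial\tau\star\partial'\tau,\partial''\tau)$ along algebraic vector fields are rational. Hence $\Pi_\Gamma\mathsf Y_\Gamma\Pi_\Gamma^{\rm T}$ is rational. We conclude that $d\log\Pi$ is single-valued, where
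\[
\Pi=\prod_\Gamma(\det\Pi_\Gamma)^{\ell_\Gamma-1}.
\]
Thus monodromy multiplies $\Pi$ by constants. Note that $\Pi=1$ at $o_{C_0}$.

\medskip\noindent
\emph{Step 3: Hodge theory.}
Let $\Sigma_\Gamma$ be the closure of $\{\mathcal W_\Gamma=0\}$ in a smooth toric surface adapted to $\Gamma$. For $b$ interior to $\Gamma$, the form $a_bx^b\mathcal W_\Gamma^{-1}\,d\log x_1\wedge d\log x_2$ has a pole only along $\Sigma_\Gamma$. The residues of these forms are a basis of $H^{1,0}(\Sigma_\Gamma)$.

The constant term $\operatorname{CT}_{b'}$ is an integral over a compact torus on which $a_{b'}x^{b'}$ dominates. This torus is null-homologous in the surface, so it is homologous to the tube over a cycle of $\Sigma_\Gamma$. Hence $\Pi_\Gamma$ is a matrix of periods of $\Sigma_\Gamma$. It follows that $\Pi$ is a non-zero period of a generator of the top Hodge line $\mathcal E$ of the polarized variation
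\[
\bigotimes_\Gamma\Big(\textstyle\bigwedge^{g(\Sigma_\Gamma)}H^1(\Sigma_\Gamma)\Big)^{\otimes(\ell_\Gamma-1)} .
\]

By Deligne's semisimplicity theorem \cite[Proposition 1.13]{Del}, this is a direct sum of complex variations of Hodge structure with irreducible monodromy. The line $\mathcal E$ lies in one summand, and the periods of its generator form the dual representation. Since $\Pi$ is an eigenvector for all monodromy, this summand has rank one. So $\mathcal E$ is flat.

Therefore the Jacobian of $\Sigma_\Gamma$ is constant whenever $\ell_\Gamma\ge2$. But one such curve has positive genus, and at $o_{C_0}$ it degenerates to a nodal union of rational curves, one for each triangle in the subdivision of $\Gamma$. Its Jacobian degenerates to a torus, which is a contradiction. \qed

\begin{example}
Let $\Delta$ be the fan polytope of $\PP(1,1,1,3,3)$. Its non-zero lattice points are the vertices $b_1,\dots,b_5$ and $b_6=(b_1+b_2+b_3)/3$. Using all of them gives a smooth $\PP^2$-bundle $X$ over $\PP^2$, with
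\[
D_1=D_2=D_3=(1,0),\qquad D_4=D_5=(0,1),\qquad D_6=(-3,1),\qquad L_1=(0,3).
\]
The hypersurface $Y$ is smooth and $H^2(X)\to H^2(Y)$ is injective, so the hypotheses of the conjecture hold. On $\{x_6=0\}=\PP^2\times\PP^1$ the equation of $Y$ is a cubic in $x_4,x_5$. So $Y$ meets this divisor in three disjoint planes, and $H^2(Y)$ is not ambient. The conjecture fails for $\Delta$, already in genus one.
\end{example}

\end{document}
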